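\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\A{{\mathcal A}}
\def\UU{\overline{\mathcal A}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\O{{\mathcal O}}
\def\T{{\mathcal T}}
\def\SM{{\mathcal S}}
\def\J{{\mathcal J}}
\def\N{{\mathbf N}}
\def\g{{\mathfrak g}}
\def\cl{{\mathrm{cl}}}
\def\ad{\operatorname{ad}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Belavin--Drinfeld quantum cluster structures]
{Belavin--Drinfeld quantum cluster structures on simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that the Poisson brackets of the Belavin--Drinfeld classification come from cluster structures. We prove the quantum version of this correspondence for every simply connected simple group and all aperiodic Belavin--Drinfeld data: the twisted quantized coordinate ring is a quantum upper cluster algebra, with the predicted number of stable variables and the predicted toric action. This includes the Cremmer--Gervais quantum group for every $n$. We also exhibit exotic cluster structures on $SL_n$, $n\ge4$, whose cluster algebra equals the upper cluster algebra, which disproves another conjecture of the same authors.
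\end{abstract}

\maketitle

\section{Introduction}

In \cite{GSVM} Gekhtman, Shapiro and Vainshtein proposed that a simple complex Lie group $G$ carries a cluster structure for each class in the Belavin--Drinfeld classification \cite{BD}. It should be compatible with the Poisson--Lie brackets of that class, and its upper cluster algebra should be the ring $\O(G)$ of regular functions. For the standard bracket this is the structure of \cite{BFZ}; the others are called \emph{exotic}. The Cremmer--Gervais bracket on $SL_n$ was treated in \cite{GSVCG,GSVmem}. The conjecture was later extended to brackets given by two Belavin--Drinfeld triples, one for the rows and one for the columns, and a combinatorial condition called \emph{aperiodicity} was singled out. When it fails, generalized cluster structures are expected in place of ordinary ones. The aperiodic case was settled for $SL_n$ in \cite{GSVple,GSVuni}. Eisner and Stella \cite{ES} constructed candidate seeds in all types and settled it for $Sp_{2n}$.

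Both sides of this correspondence are classical limits. Compatible brackets are quantized by quantum cluster algebras \cite{BZ}, and Belavin--Drinfeld brackets by twists of the quantized coordinate ring $\O_q(G)$ \cite{ESS,IO}. Do the two quantizations agree? For the standard bracket this is the Berenstein--Zelevinsky conjecture, proved for double Bruhat cells in \cite{GY,QY} and for the whole group in \cite{QY}. To our knowledge, the answer was not known for any nontrivial triple. The classical proofs rest on determinantal identities and on codimension two arguments, and neither is available in the twisted quantum algebras.

In this paper we show that the two quantizations agree for all aperiodic data, in all Lie types. The starting point is that the raising operators act on $\O_q(G)$ as $q$-commutators with certain ratios of minors $W_a$. These are quantum analogues of the terms of the Berenstein--Kazhdan potential \cite{BK}; related constructions appear in \cite{BS,GS}. Substituting the $W_a$ into the twist, we embed the twisted algebra into a quantum torus. This embedding quantizes the rational Poisson map of \cite{GSVuni}. Each arrow $a\mapsto\gamma a$ of the triple then yields one new exchange relation, given by the polar part of $W_a+W_{\gamma a}$. We use the theorem of \cite{QY}, but no classical result on exotic structures. Setting $q=1$ gives the existence of the classical structures by an argument uniform in the type.

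Section~\ref{prelim} recalls quantum cluster structures and the standard structure on $\O_q(G)$. In Section~\ref{main} we define the twisted algebras, state the main theorem, describe the initial seed, and split the proof into four intermediate theorems. These are proved in Sections~\ref{twist}--\ref{compl}. Section~\ref{gapsec} disproves the conjecture of \cite{GSVCG,GSVmem} that every exotic cluster algebra is smaller than its upper cluster algebra. The last section lists what remains open.

\section{Quantum cluster structures and the standard quantum group}\label{prelim}

Put $q=e^\hbar$, $\K=\bigcup_N\C(q^{1/N})\subset\C((\hbar))$ and $R=\K\cap\C[[\hbar]]$. Then $R$ is a discrete valuation ring with maximal ideal $(q-1)$. Reduction modulo this ideal is called \emph{specialization} and is denoted by the superscript $\cl$.

A lattice $M$ with a rational skew form $\Lambda$ defines a \emph{based quantum torus} $\T$ over $\K$, with basis $X^m$, $m\in M$, and product $X^mX^n=q^{\Lambda(m,n)/2}X^{m+n}$. A \emph{monomial} is a nonzero multiple of some $X^m$; linear forms on $M$ will be evaluated on monomials. A \emph{quantum seed} $\Sigma$ in $\T$ consists of a basis $(m_k)_{k\in S}$ of $M$, with dual basis $(v_k)$, a partition of $S$ into \emph{mutable} and \emph{stable} indices, and vectors $b_k\in M$, for $k$ mutable, such that
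\begin{equation}\label{compat}
\Lambda(b_k,\cdot\,)\in\Q_{>0}\,v_k .
\end{equation}
After replacing $q$ by a root, this is the definition of \cite{BZ}. The variables of $\Sigma$ are $x_k=X^{m_k}$. The extended exchange matrix is $(v_l(b_k))$, and it has full rank by \eqref{compat}. Mutation at $k$ replaces $x_k$ by
\[
x_k'=X^n+X^{n+b_k},\qquad n=-m_k+\sum_l\max(0,-v_l(b_k))\,m_l .
\]
The cluster algebra $\A(\Sigma)$ is generated by the variables of all seeds obtained by mutations. The upper cluster algebra $\UU(\Sigma)$ consists of the elements that are Laurent polynomials in each of these seeds. \emph{Stable variables are never inverted.}

Let $\T^{(k)}$ be the subalgebra generated by the monomials with $v_k\ge0$ and, if $k$ is mutable, by $x'_k$. Here $x_k'$ may be replaced by $X^n+X^{n+b_k}$ for any $n$ with $v_k(n)=-1$. The algebra $\T^{(k)}$ is graded by $v_k$, and for mutable $k$ its component of degree $-p<0$ is the component of degree zero times $(x_k')^p$. The order of vanishing at a stable variable does not depend on the seed \cite[Sect.~2.1]{QY}. Together with the theorem on upper bounds \cite[Sect.~5]{BZ}, this gives
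\begin{equation}\label{bound}
\UU(\Sigma)=\bigcap_{k\in S}\T^{(k)} .
\end{equation}
The same holds for the specialized seed $\Sigma^\cl$, by \cite{BFZ}.

\begin{lemma}\label{basic}
{\rm(i)} A seed is determined by its based torus and its upper cluster algebra.

{\rm(ii)} Fix a translation invariant total order on $M$, and extend leading terms multiplicatively to fractions. For any seed obtained from $\Sigma$ by mutations, each basis element of its torus has a leading term of the form $X^m$.
\end{lemma}

\begin{proof}
(i) The $m_k$ freely generate the monoid $\{m: X^m\in\UU\}$. The algebra $\T^{(k)}$ is generated by $\UU$ and the monomials with $v_k\ge0$. It determines $\pm b_k$, and \eqref{compat} fixes the sign.

(ii) Use induction on the number of mutations, adding the claim that the leading exponents of the variables form a basis of $M$. Leading terms obey the same commutation relations as the variables, so it suffices to treat the new variable $x_k'$. Its two summands have distinct leading exponents, and either of them can replace that of $x_k$ in the basis.
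\end{proof}

Let $G$ be a simply connected simple complex group of rank $r$ with Lie algebra $\g$. We use the coproduct $\mathsf E\mapsto\mathsf E\otimes1+\mathsf K\otimes\mathsf E$, $\mathsf F\mapsto\mathsf F\otimes\mathsf K^{-1}+1\otimes\mathsf F$ on the Chevalley generators of $U_q(\g)$. The algebra $\O_q(G)=\bigoplus_\lambda V(\lambda)^*\otimes V(\lambda)$ is a module algebra over $U_q(\g\oplus\g)$. The second copy of $U_q(\g)$ acts on $V(\lambda)$. The first acts on $V(\lambda)^*$ through the involution $\tau:\mathsf E\mapsto-\mathsf F$, $\mathsf K\mapsto\mathsf K^{-1}$, which reverses the coproduct. Classically, $G\times G$ acts by $(g_1,g_2)\cdot g=g_1gg_2^T$.

Let $I=\{1,\dots,r\}\times\{1,2\}$ index the simple roots $\alpha_a$ and fundamental weights $\omega_a$ of $\g\oplus\g$. Let $P$ be its weight lattice, and put $q_a=q^{(\alpha_a,\alpha_a)/2}$. The weight of a homogeneous element $x$ is denoted by $|x|\in P$. The quantum minor $\Delta_{u\omega_i,v\omega_i}$ of \cite{BZ} is an extremal vector of weight $(u\omega_i,v\omega_i)$. Define an involution of $I$ by $(i,1)^\dagger=(i^*,2)$, where $\omega_{i^*}=-w_0\omega_i$, and let $D_a$ be the minor of weight $-\omega_a+\omega_{a^\dagger}$. Then
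\begin{equation}\label{kill}
\mathsf E_bD_a=0\quad(b\ne a),\qquad \mathsf F_bD_a=0\quad (b\neq a^\dagger),
\end{equation}
and $\mathsf E_aD_a$ is a power of $q$ times another minor, which we call $\Delta_a$. Moreover, $D_ax=\kappa_a(|x|)\,xD_a$ for a character $\kappa_a$ of $P$ \cite[9.1.5]{Jo}.

A \emph{double reduced word} is a chain of pairs $(u,v)$ of Weyl group elements from $(e,w_0)$ to $(w_0,e)$ in which, at each step, either $u$ goes up or $v$ goes down by one in the right weak order.

\begin{theorem}[{\cite{BZ,GY}, \cite[Theorems A and B]{QY}}]\label{standard}
The minors $\Delta_{u\omega_i,v\omega_i}$, with $(u,v)$ running through a double reduced word, are the variables of a quantum seed $\Sigma_0$ with $\UU(\Sigma_0)=\O_q(G)$. Its stable variables are the $D_a$, and its exchange relations are homogeneous. All these seeds are mutation equivalent.
\end{theorem}

We write the index set of $\Sigma_0$ as $S=S_0\sqcup I$, where $a\in I$ labels $D_a$, and denote its dual basis by $(o_k)$. For $f\in\T$, let $o_k(f)$ be the minimum of $o_k$ over the terms of $f$. Every minor occurs in some seed of Theorem~\ref{standard}, so $o_a$ vanishes on all minors except $D_a$. By \eqref{bound}, an element $x\in\O_q(G)$ is divisible by $D_a$ if and only if $o_a(x)>0$.

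\section{Main results}\label{main}

It is convenient to treat rows and columns together. By a \emph{Belavin--Drinfeld triple} we mean a bijection $\gamma:\Gamma_1\to\Gamma_2$ between subsets of $I$ that preserves scalar products of roots and has no cycles. Terms with an undefined index $\gamma^ka$ are understood to be zero. The triple is \emph{aperiodic} if the map
\[
a\mapsto a^+=(\gamma a)^\dagger,\qquad a\in\Gamma_1,
\]
has no cycles either. When $\gamma$ preserves both copies of the Dynkin diagram, this is the condition of \cite{GSVple,GSVuni,ES}. We fix a linear form $\eta:P\to\mathbb Z$ with $\eta(\alpha_a)>\eta(\alpha_{\gamma a})$ for all $a\in\Gamma_1$.

The continuous parameter of the classification is a skew form $s$ on $P$, which we take to be rational, such that $2s(\alpha_a-\alpha_{\gamma a},\cdot\,)=-(\alpha_a+\alpha_{\gamma a},\cdot\,)$ for $a\in\Gamma_1$. Such forms exist, since $\gamma$ is an isometry and the vectors $\alpha_a-\alpha_{\gamma a}$ are independent. Put $\chi(\lambda,\lambda')=q^{(\lambda,\lambda')+2s(\lambda,\lambda')}$, and define operators
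\begin{gather*}
E_ax=(q_a-q_a^{-1})q^{s(\alpha_a,|x|)}\mathsf E_ax,\qquad F_ax=q^{s(\alpha_a,|x|)}\mathsf F_ax,\\
K_ax=\chi(\alpha_a,|x|)x,\qquad K'_ax=\chi(|x|,\alpha_a)^{-1}x .
\end{gather*}
They generate the multiparameter quantum group $U$, in which
\begin{equation}\label{rel}
\begin{gathered}
\Delta E_a=E_a\otimes1+K_a\otimes E_a,\qquad \Delta F_a=F_a\otimes K_a'+1\otimes F_a,\\
[E_a,F_b]=\delta_{ab}(K_a-K_a').
\end{gathered}
\end{equation}
As in \cite{IO}, the condition on $s$ reads
\begin{equation}\label{cartan}
K_a=K'_{\gamma a},\qquad a\in\Gamma_1 .
\end{equation}
It implies $\chi(\alpha_{\gamma a},\alpha_{\gamma b})=\chi(\alpha_a,\alpha_b)$.

Let $\O_s$ be $\O_q(G)$ with the product of $x$ and $y$ multiplied by $q^{s(|x|,|y|)}$. This is a $U$-module algebra. Since the $X^{b_k}$ have weight zero, Theorem~\ref{standard} holds for $\O_s$, with the same variables and a modified $\Lambda$. From now on $\T\supset\O_s$ denotes the modified torus of $\Sigma_0$.

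Let $U^+$ and $U^-$ be the subalgebras generated by the $E_a$ and by the $F_a$, graded by the number of generators.

\begin{proposition}\label{Jprop}
There is a unique series $J=\sum_nJ_n$, with $J_n\in U_n^-\otimes U_n^+$, such that
\[
J_0=1,\qquad J_1=\sum_a\sum_{k\ge1}F_{\gamma^ka}\otimes E_a,\qquad
(\Delta\otimes1)(J)J_{12}=(1\otimes\Delta)(J)J_{23}.
\]
\end{proposition}

Twists attached to Belavin--Drinfeld triples were found in \cite{ESS}, and in this shape, up to conventions, in \cite{IO}. We give a construction suited to our purpose in Section~\ref{twist}. Writing $J=\sum J'\otimes J''$, let $\O_{\gamma,s}$ be the space $\O_s$ with the associative product
\[
x*y=\sum(J'x)(J''y).
\]
It quantizes the bracket on $G$ induced by $\mathbf r-\mathbf r^{21}$, where
\begin{equation}\label{rmat}
\mathbf r=\tfrac12(\ ,\ )+s+\sum_{\beta>0}\mathsf f_\beta\otimes \mathsf e_\beta+\sum_{\beta>0}\sum_{k\ge1}\gamma^k(\mathsf f_\beta)\wedge \mathsf e_\beta,\qquad(\mathsf e_\beta,\mathsf f_\beta)=1,
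\end{equation}
is the Belavin--Drinfeld R-matrix of $\g\oplus\g$; see Section~\ref{compl}.

Suppose that $(\gamma_1,s_1)$ and $(\gamma_2,s_2)$ are data for $\g$ itself, with twists $\J_1$, $\J_2$ of the form $q^sJ$. We check in Section~\ref{twist} that for $\gamma=\gamma_1^{-1}\sqcup\gamma_2$ and $s=(-s_1)\oplus s_2$, the algebra $\O_{\gamma,s}$ is isomorphic to the usual two-sided twist of $\O_q(G)$ by $\J_2$ and $\J_1^{-1}$. If the two data coincide, this is the Hopf algebra of functions on the Belavin--Drinfeld quantum group. If one of them is trivial, then $\gamma$ is always aperiodic.

Our main result is the quantum counterpart of parts (i)--(iv) of \cite[Conjecture~3.1]{GSVCG}.

\begin{theorem}\label{mainthm}
For any $G$, any aperiodic triple $\gamma$ and any $s$ as above, the algebra $\O_{\gamma,s}$ has a quantum seed $\Sigma_\gamma$ such that

{\rm(i)} there are $2r-|\Gamma_1|$ stable variables, and the extended exchange matrix has full rank and is independent of $s$;

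{\rm(ii)} $\O_{\gamma,s}=\UU(\Sigma_\gamma)$;

{\rm(iii)} the global toric action is that of the subtorus of $G\times G$ on which $\alpha_a=\alpha_{\gamma a}$ for all $a\in\Gamma_1$;

{\rm(iv)} $\Sigma_\gamma$ specializes to a seed on $G$ with upper cluster algebra $\O(G)$, compatible with all brackets in the class of $\gamma$.

\noindent The mutation class of $\Sigma_\gamma$ is independent of the double reduced word used to construct it.
\end{theorem}

\begin{corollary}
For aperiodic $\gamma$, the algebra $\O_{\gamma,s}$ becomes a quantum torus after inverting $\dim G$ elements. In particular, it has the quantum Gelfand--Kirillov property.
\end{corollary}

For the Cremmer--Gervais quantum group, $\gamma(i,1)=(i-1,1)$ and $\gamma(i,2)=(i+1,2)$. Then $(i,1)^{++}=(i-2,1)$, so Theorem~\ref{mainthm} applies for every $n$.

To describe the seed, put
\[
W_a=(1-q_a^{-2})^{-1}E_a(D_a)D_a^{-1}\in\T,\qquad a\in I .
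\]
In a standard seed containing $\Delta_a$, this is $q^{t_a}$ times a basis element of weight $\alpha_a$, for some $t_a\in\Q$. We rescale all standard seeds by the automorphism $x\mapsto q^{\xi(|x|)}x$, where $\xi$ is linear and $\xi(\alpha_a)=t_a$. Thus we may and do assume $t_a=0$.

\begin{theorem}\label{homthm}
The assignment $E_a\mapsto W_a$ defines a homomorphism $\mu:U^+\to\T$. For any triple $\gamma$, the map
\[
\Phi:\O_{\gamma,s}\to\T,\qquad \Phi(x)=\sum(J'x)\,\mu(J''),
\]
is a homomorphism of algebras.
\end{theorem}

For $j\in I$, let $\varepsilon_j$ be the linear form on $M$ whose value on a variable $x$ of $\Sigma_0$ is $\max(0,\langle|x|,\alpha_j^\vee\rangle)$. Put
\[
v_a=o_a-\varepsilon_{\gamma a}\quad(a\in\Gamma_1),\qquad v_k=o_k\quad(k\in S\setminus\Gamma_1).
\]

\begin{theorem}\label{seedthm}
Let $\gamma$ be aperiodic. The forms $v_k$ are dual to a basis of $M$. For $a\in\Gamma_1$, each of $W_a$ and $W_{\gamma a}$ has exactly one term with $v_a<0$. These terms are basis elements $X^{n_a}$ and $X^{n_a'}$, both with $v_a=-1$. The vectors $b_a=n_a-n_a'$, together with the vectors $b_k$ of $\Sigma_0$, define a quantum seed $\Sigma_\gamma$ in $\T$ with mutable set $S_0\sqcup\Gamma_1$.
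\end{theorem}

So each variable of $\Sigma_\gamma$ is a minor times a monomial in the $D_a$, as in the classical seeds of \cite{GSVuni,ES}.

\begin{theorem}\label{laurent}
If $\gamma$ is aperiodic, then $\Phi(\O_{\gamma,s})\subseteq\UU(\Sigma_\gamma)$.
\end{theorem}

\begin{theorem}\label{onto}
If $\gamma$ is aperiodic, then $\Phi$ is an isomorphism of $\O_{\gamma,s}$ onto $\UU(\Sigma_\gamma)$. It specializes to an isomorphism of $\O(G)$ onto $\UU(\Sigma_\gamma^\cl)$.
\end{theorem}

\section{The twist and the homomorphism $\Phi$}\label{twist}

Aperiodicity is not needed in this section. We write $e_a$ for $E_a$ regarded as an element of $U^+$ rather than as an operator. For an automorphism $\sigma$, a \emph{$\sigma$-derivation} is a linear map satisfying $\partial(uv)=\partial(u)\sigma(v)+u\partial(v)$. We use the multiparameter forms of some standard facts, see \cite[Sections~1.2, 3.1 and 33.1]{Lu}.

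\smallskip
(a) The defining relations of $U^+$ are the Serre relations $(\ad e_a)^{1-\langle\alpha_b,\alpha_a^\vee\rangle}e_b=0$, $a\ne b$, where $(\ad e_a)u=e_au-K_a(u)e_a$. The $F_a$ satisfy the opposite relations.

(b) $U^+$ has a $K_a$-derivation $\partial_a$ and a $K'_a$-derivation $\partial'_a$ with $\partial_ae_b=\partial'_ae_b=\delta_{ab}$. The common kernel of the $\partial_a$ is $\K$. Each of the families $d_a=K_a^{-1}\partial_a$ and $d'_a=(K_a')^{-1}\partial'_a$ satisfies the Serre relations, and $\partial_a$ commutes with $d_b'$.

(c) If two families $Y_a$, $Z_a$ satisfy the Serre relations and $Z_bY_a=\chi(\alpha_b,\alpha_a)Y_aZ_b$, then the family $Y_a+Z_a$ satisfies them too. This expresses the braided coproduct of $U^+$.
\smallskip

Let $\mathcal B$ be a $U$-module algebra that is a sum of finite-dimensional weight modules. Let $\SM=\mathcal B\otimes U^+$ be the smash product, with the cross relation
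\begin{equation}\label{cross}
e_ax=E_a(x)+K_a(x)e_a,\qquad x\in\mathcal B .
\end{equation}
It is $P$-graded and acts on $\mathcal B$. For $x\in\mathcal B$ and $u\in U^+$ put
\[
\partial_a(xu)=x\,\partial_a(u),\qquad \vartheta_a(xu)=F_a(x)K'_a(u)+x\,\partial_a'(u).
\]
These are a $K_a$-derivation and a $K_a'$-derivation of $\SM$. Indeed, one only has to check that the Leibniz rules respect \eqref{cross}; this is immediate for $\partial_b$, and for $\vartheta_b$ it is the last relation in \eqref{rel}. By (b),
\begin{equation}\label{qcomm}
\partial_a\vartheta_b=\chi(\alpha_a,\alpha_b)^{-1}\vartheta_b\partial_a .
\end{equation}
By \eqref{cartan}, $\nabla_a=\partial_a-\vartheta_{\gamma a}$ is a $K_a$-derivation for each $a\in I$. Hence the common kernel $\SM^\nabla$ of the $\nabla_a$ is a subalgebra. With $\pi_a=d_a-d'_{\gamma a}$ we have
\begin{equation}\label{nabla}
\nabla_a(xu)=x\,K_a(\pi_au)-F_{\gamma a}(x)K_a(u).
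\end{equation}

\begin{proof}[Proof of Proposition~\ref{Jprop}]
By (b) and \eqref{cartan}, $d'_{\gamma b}d_a=\chi(\alpha_b,\alpha_a)d_ad'_{\gamma b}$. Since $\gamma$ preserves $\chi$, it follows from (b) and (c) that $e_a\mapsto\pi_a$ is a representation $\pi$ of $U^+$ on itself. The common kernel of the $\pi_a$ is $\K$. Indeed, $d_a$ lowers the $\eta$-weight by more than $d'_{\gamma a}$ does, so the lowest $\eta$-component of an element of this kernel in $U_n^+$ is killed by all $d_a$. By induction on $n$, the pairing $\langle u,w\rangle=\pi(u)w$ on $U_n^+$ is therefore perfect.

Let $\{u_i\}$ and $\{w_i\}$ be dual homogeneous bases of $U^+$. Let $\phi:U^+\to U^-$ be the antihomomorphism $e_a\mapsto F_{\gamma a}$, and put $J=\sum\phi(u_i)\otimes w_i$. Since $\langle u,\pi_aw\rangle=\langle ue_a,w\rangle$, we get
\begin{equation}\label{rec}
(1\otimes\pi_a)J=(F_{\gamma a}\otimes1)J,\qquad a\in I .
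\end{equation}
This recursion determines $J$ from $J_0=1$, and it gives the stated $J_1$.

For $x\in\mathcal B$ put $\hat x=\sum(J'x)J''\in\SM$; the sum is finite. By \eqref{nabla} and \eqref{rec}, $\hat x\in\SM^\nabla$. An element of $\SM^\nabla$ is determined by its value on $1\in\mathcal B$, because its component of lowest degree in $U^+$ is killed by all $\pi_a$. Now $\hat x\hat y\in\SM^\nabla$ sends $1$ to $x*y$, so
\begin{equation}\label{hat}
\hat x\,\hat y=\widehat{x*y}.
\end{equation}
Thus $*$ is associative. Taking for $\mathcal B$ the tensor algebra of an arbitrary finite-dimensional weight module, we obtain the twist equation.

Conversely, let $J$ be any series as in the proposition. For $u\in U^+$, the relations \eqref{rel} give the following identities in $U$:
\[
\Delta u=u\otimes1+\sum_aK_a\cdot d_a(u)\otimes E_a+\cdots,\qquad [u,F_b]=K_b\cdot d_b(u)-K'_b\cdot d'_b(u).
\]
Put $Z_b=(1\otimes K_b)\cdot\big((1\otimes\pi_b)J-(F_{\gamma b}\otimes1)J\big)$. By these identities and \eqref{cartan}, comparing the coefficients of $E_a$ in the third factor of the twist equation gives $\sum_{k\ge0}Z_{\gamma^ka}=0$. Hence all $Z_a$ vanish, and $J$ satisfies \eqref{rec}.
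\end{proof}

We can now justify the comparison with two-sided twists made in Section~\ref{main}. A twist $\J$ is a tensor structure on the forgetful functor, and tensor functors preserve duals. So, up to an isomorphism of algebras, the transpose of $\J^{-1}$ on the factors $V(\lambda)^*$ can be replaced by the action of $\J_{21}$ on the dual modules. In terms of the first copy of $U_q(\g)$ this is the twist $(\tau\otimes\tau)\J_{21}$. It has the shape prescribed by Proposition~\ref{Jprop} for the data $(\gamma^{-1},-s)$, and the claim follows from uniqueness.

\begin{lemma}\label{inner}
On the localization of $\O_s$ at the elements $D_b$ we have
\begin{equation}\label{inn}
E_a(x)=W_ax-K_a(x)W_a .
\end{equation}
Further, $F_bW_a=\delta_{ab}$ for $b\ne a^\dagger$. For $b\ne a$, the element $E_a^m(W_b)$ is a multiple of $(E_a^mE_bD_b)D_b^{-1}$.
\end{lemma}

\begin{proof}
Write $D_ax=\kappa(|x|)xD_a$ in $\O_s$, where $\kappa$ is a character. Applying $F_a$, which kills $D_a$, we find $\kappa(\alpha_a)=\chi(|D_a|,\alpha_a)$. Hence
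\begin{equation}\label{kappa}
\chi(\alpha_a,|D_a|)\,\kappa(\alpha_a)=q^{2(\alpha_a,|D_a|)}=q_a^{-2}.
\end{equation}
Applying $E_a$ instead and using \eqref{kappa}, we get
\[
E_a(D_a)x-\kappa(|x|)K_a(x)E_a(D_a)=\kappa(|x|)(1-q_a^{-2})E_a(x)D_a .
\]
Multiplication by $D_a^{-1}$ on the right gives \eqref{inn} on $\O_s$, and hence on the localization. Next,
\[
F_a\big(E_a(D_a)D_a^{-1}\big)=(K_a'-K_a)(D_a)\,K_a'(D_a^{-1})=1-q_a^{-2}.
\]
The remaining claims follow from \eqref{kill}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homthm}]
Let $m=1-\langle\alpha_b,\alpha_a^\vee\rangle$. The Serre relation expresses $E_a^mE_b$ through words ending in $E_a$, and these kill $D_b$. So $E_a^m(W_b)=0$, which by \eqref{inn} is the Serre relation for $W_a$ and $W_b$. Thus $\mu$ is well defined. Take $\mathcal B=\O_s$. By \eqref{cross} and \eqref{inn}, $\mu$ extends to a homomorphism $\SM\to\T$ that is the identity on $\O_s$. Then $\Phi(x)=\mu(\hat x)$, and the theorem follows from \eqref{hat}.
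\end{proof}

\section{The initial seed and the Laurent property}\label{seedsec}

We first identify the extreme terms of the $W_a$ from their commutation relations.

\begin{lemma}\label{wlem}
The part $w_a$ of $W_a$ with $o_a=-1$ is a basis element of $\T$, and
\begin{equation}\label{wa}
w_ax=q_a^{2o_a(x)}K_a(x)\,w_a
\end{equation}
for every monomial $x$. Distinct basis elements of equal weight induce distinct inner automorphisms of $\T$.
\end{lemma}

\begin{proof}
Since $o_a(\Delta_a)=0$, we have $o_a(W_a)=-1$, so $w_a\neq0$. It suffices to check \eqref{wa} on the variables $x$ of $\Sigma_0$. For $x\ne D_a$, take the part with $o_a=-1$ in \eqref{inn}; the left side contributes nothing, as it lies in $\O_s$. For $x=D_a$, use $D_aW_a=\kappa(\alpha_a)W_aD_a$ and \eqref{kappa}.

A central monomial of weight zero has $o_a=0$ for $a\in I$ by \eqref{wa}, and $o_k=0$ for $k\in S_0$ by \eqref{compat}. So it is constant, which proves the last claim. All terms of $w_a$ have weight $\alpha_a$ and satisfy \eqref{wa}, so there is only one. Its coefficient is $1$ by Lemma~\ref{basic}(ii), applied to an order refining $-o_a$.
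\end{proof}

For $f\in\T$, let $\varepsilon_j(f)$ be the \emph{maximum} of $\varepsilon_j$ over the terms of $f$.

\begin{lemma}\label{elem}
If $f\neq0$ lies in the localization of $\O_s$ at the $D_b$ with $b\ne j^\dagger$, then $\varepsilon_j(f)$ is the largest $n$ with $F_j^nf\ne0$. The part $w'_j$ of $W_j$ with $\varepsilon_j=1$ is a basis element of $\T$, and for every monomial $x$,
\begin{equation}\label{wj}
w'_jx=q_j^{2\varepsilon_j(x)}K'_j(x)\,w'_j .
\end{equation}
\end{lemma}

\begin{proof}
On this localization $F_j$ is locally nilpotent; call the number $n$ the $F_j$-degree. By the $q$-Leibniz rule it is additive on products, so the associated graded ring is a domain. On the variables of $\Sigma_0$ the $F_j$-degree equals $\varepsilon_j$, since they are extremal vectors.

Map the skew polynomial ring in these variables to the associated graded ring by sending each variable to its symbol. The kernel is a $P$-graded ideal containing no monomial. Suppose that it contains a nonzero homogeneous element $f$, and take $f$ with the fewest terms. By the last claim of Lemma~\ref{wlem}, there are a variable $x$ and a scalar $c$ such that $xf-cfx$ is nonzero and has fewer terms, a contradiction. So the kernel is zero. This proves the first claim for polynomials, and it follows in general by clearing denominators.

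Since $F_jW_j=1$, we get $\varepsilon_j(W_j)=1$. For a variable $x$ with $\varepsilon_j(x)=n$, the Leibniz rule gives
\[
F_j^{n+1}(W_jx)=\sum_{i=0}^nq_j^{2i}\,F_j^nK_j'x,\qquad F_j^{n+1}(xW_j)=\sum_{i=0}^nq_j^{-2i}\,F_j^nx .
\]
Hence $\varepsilon_j\big(W_jx-q_j^{2n}K_j'(x)W_j\big)\le n$, which yields \eqref{wj}. We conclude as in Lemma~\ref{wlem}.
\end{proof}

\begin{lemma}\label{mixed}
If $j\notin\{a,a^\dagger\}$, then $\varepsilon_j(w_a)=0$.
\end{lemma}

\begin{proof}
The quotient $\O_s/D_a\O_s$ is a domain, since taking the part with $o_a=0$ embeds it into $\T$. As $F_jD_a=0$, the operator $F_j$ acts on the quotient, and the $F_j$-degree there is additive.

A minor $x\ne D_a$ keeps its $F_j$-degree in the quotient. Indeed, the last nonzero vector $F_j^nx$ is proportional either to $x$ or to a minor whose weight is negative on $\alpha_j^\vee$, and such a minor is not $D_a$.

The part of $\Delta_a$ with $o_a=0$ is proportional to $w_aD_a$. Write it as $y_1^{-1}y_2$, where $y_1$, $y_2$ are monomials with nonnegative exponents not involving $D_a$. Then $y_1\Delta_a=y_2$ in the quotient. Since $F_j\Delta_a=0$, we get $\varepsilon_j(y_1)=\varepsilon_j(y_2)$. It remains to note that $\varepsilon_j(D_a)=0$.
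\end{proof}

\begin{proof}[Proof of Theorem~\ref{seedthm}]
Modulo the forms $o_k$, $k\in S_0$, we have $v_a\equiv o_a-o_{a^+}$ for $a\in\Gamma_1$. By aperiodicity, the passage from $(o_k)$ to $(v_k)$ is unitriangular. Condition \eqref{compat} for $k\in S_0$ is unchanged.

Let $a\in\Gamma_1$ and $j=\gamma a$. Then $j\neq a$, and $j\ne a^\dagger$ because $a^+\ne a$. Write $w_a=X^{n_a}$, $w_j'=X^{n_a'}$ and $b_a=n_a-n'_a$. Since $q_a=q_j$ and $K_a=K_j'$, formulas \eqref{wa} and \eqref{wj} give
\[
X^{b_a}xX^{-b_a}=q_a^{2o_a(x)-2\varepsilon_j(x)}x .
\]
That is, $\Lambda(b_a,\cdot\,)=(\alpha_a,\alpha_a)v_a$, which is \eqref{compat}. In particular $v_a(b_a)=0$. By Lemma~\ref{mixed}, $v_a(n_a)=-1$, and hence $v_a(n_a')=-1$. Finally, $\varepsilon_j(W_a)=0$ and $o_a(W_j)\ge0$. So all terms of $W_a-w_a$ and of $W_j-w_j'$ have $o_a\ge0$ and $\varepsilon_j\le0$, and therefore $v_a\ge0$.
\end{proof}

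From now on $\T^{(k)}$ refers to $\Sigma_\gamma$. Theorem~\ref{seedthm} shows that
\begin{equation}\label{sumW}
W_a+W_{\gamma a}\in\T^{(a)},\qquad a\in\Gamma_1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{laurent}]
By \eqref{bound}, we must show that $\mu(\SM^\nabla)\subseteq\T^{(k)}$ for all $k$. For $k\in S_0$ the algebra $\T^{(k)}$ is the same as for $\Sigma_0$. It contains $\O_s$ and all $D_b^{-1}$, hence all of $\mu(\SM)$.

Fix $a\in I$. Let $\mathcal C\subset\SM$ be the subalgebra generated by $\O_s$ and the elements $(\ad e_a)^me_b$ with $b\ne a$, $m\ge0$. It is stable under $\ad e_a$, so $\SM=\sum_n\mathcal Ce_a^n$. It is killed by $\partial_a$, and $\partial_a(ce_a^n)$ is a nonzero multiple of $ce_a^{n-1}$ for $c\in\mathcal C$ and $n>0$. Hence the sum is direct and $\mathcal C=\ker\partial_a$. By Lemma~\ref{inner},
\begin{equation}\label{oC}
o_a(\mu(c))\ge0,\qquad c\in\mathcal C .
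\end{equation}
If $a\notin\Gamma_1$, then $\ker\nabla_a=\mathcal C$ and $v_a=o_a$, so we are done.

Let $a\in\Gamma_1$ and $j=\gamma a$. Put $\mathcal Z=\mathcal C\cap\ker\vartheta_j$. We claim that
\begin{equation}\label{kernel}
\ker\nabla_a=\sum_n\mathcal Z\,(e_a+e_j)^n .
\end{equation}
The right side lies in the kernel, since $\nabla_a(e_a+e_j)=0$. Conversely, let $z=\sum_{i\le n}c_ie_a^i$ lie in the kernel, with $c_i\in\mathcal C$. By \eqref{qcomm}, $\vartheta_j$ preserves $\mathcal C$. So the coefficient of $e_a^n$ in $\nabla_az$ is a nonzero multiple of $\vartheta_jc_n$, and $c_n\in\mathcal Z$. As $e_j\in\mathcal C$, the element $z-c_n(e_a+e_j)^n$ has lower degree in $e_a$, and \eqref{kernel} follows by induction.

In view of \eqref{sumW}--\eqref{kernel}, it remains to prove that $\varepsilon_j(\mu(c))\le0$ whenever $\vartheta_jc=0$. Write $\SM=\SM'\otimes U''$. Here $\SM'$ is generated by $\O_s$ and the $e_b$ from the copy of the Dynkin diagram that contains $j$, and $U''$ is generated by the other $e_b$. Since $\vartheta_j$ kills $U''$, its kernel is $(\SM'\cap\ker\vartheta_j)\,U''$. By Lemma~\ref{inner}, $\mu\vartheta_j=F_j\mu$ on the generators of $\SM'$, hence on $\SM'$. So $\varepsilon_j\le0$ on $\mu(\SM'\cap\ker\vartheta_j)$ by Lemma~\ref{elem}. For $e_b\in U''$, the weights of the minors $\Delta_b$ and $D_b$ agree on $\alpha_j^\vee$, so $\varepsilon_j(W_b)=0$. Thus $\varepsilon_j\le0$ on $\mu(U'')$ as well.
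\end{proof}

\section{Specialization and completeness}\label{compl}

We prove that $\Phi$ is onto at $q=1$, and then lift this by a dimension count, in the spirit of \cite{GLS}.

Let $\O_R$ be the usual $R$-form of $\O_s$. It is compatible with the Peter--Weyl decomposition and specializes to $\O(G)$. Let $\T_R$ be the $R$-span of the $X^m$. The classical minors of a double reduced word are algebraically independent \cite{FZ}. Clearing denominators, we see that $\O_R=\O_s\cap\T_R$, and that this inclusion specializes to the inclusion $\O(G)\subset\T^\cl$.

Let $B\supset N$ be the Borel subgroup of $G$ and its unipotent radical. Put $\N=N\times N$, with simple root subgroups $\mathsf x_a(t)$, $a\in I$. Then $F_a$ specializes to the derivative along $g\mapsto\mathsf x_a(t)\cdot g$. Let $U_R^+$ consist of those $u\in U^+$ all of whose iterated $\partial$-derivatives have constant term in $R$. This is the $R$-form spanned by the dual PBW basis, and it specializes to $\O(\N)$; see \cite{DP,GLSq}. The operators $\partial_a$ and $\partial'_a$ specialize to the derivatives along $n\mapsto n\mathsf x_a(t)$ and $n\mapsto\mathsf x_a(t)n$.

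Let $\gamma$ also denote the endomorphism of $\N$ that sends $\mathsf x_a(t)$ to $\mathsf x_{\gamma a}(t)$, or to $1$ if $a\notin\Gamma_1$. On the open set $G^\circ$ where no $D_a$ vanishes, define $\nu=(\nu_1,\nu_2):G^\circ\to\N$ by $gB=\nu_1w_0B$ and $g^TB=\nu_2w_0B$. Put
\[
H(g)=\cdots\gamma^2(\nu(g))\,\gamma(\nu(g)),\qquad h(g)=H(g)\cdot g .
\]
For a pair of triples, $h$ is the map of \cite[Sect.~3.1]{GSVuni}.

\begin{lemma}\label{spec}
$\Phi(\O_R)\subseteq\T_R$, and $\Phi$ specializes to $h^*$.
\end{lemma}

\begin{proof}
Let $f\in\O(G\times\N)$ be killed by all $\nabla_a^\cl$. Then $f(g,nm)=f(\gamma(m)\cdot g,\gamma(m)n)$ for $m=\mathsf x_a(t)$, and hence for all $m\in\N$. Iterating this with $n=1$ gives
\begin{equation}\label{flow}
f(g,m)=f\big(\cdots\gamma^2(m)\gamma(m)\cdot g,\,1\big).
\end{equation}
Let $x\in\O_R$. If $\hat x$ were not in $\O_R\otimes U_R^+$, some multiple $(q-1)^p\hat x$ with $p>0$ would specialize to a nonzero such $f$ with $f(g,1)=0$, contrary to \eqref{flow}. So $\hat x$ specializes to the function \eqref{flow} with $f(g,1)=x^\cl(g)$.

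It remains to show that $\mu$ specializes to $\nu^*$. By symmetry, it suffices to take a homogeneous $u\in U^+_R$ of positive degree from the first copy of the diagram. Then $\mu(u)$ is killed by the $E_b$ of the second copy and has weight zero for that copy. Also $F_b\mu(u)=\mu(\partial'_bu)$ for $b$ in the first copy, and these elements lie in $\T_R$ by induction on the degree. If $\mu(u)\notin\T_R$, a multiple of it specializes to a nonzero $N$-invariant rational function of nonzero weight on $G/B$. This is impossible, as $N$ has an open orbit. So $\mu$ specializes to the pullback along an $N$-equivariant morphism $Nw_0B/B\to N$. Functions of nonzero weight vanish at $w_0B$, so this point is sent to $1$, and the morphism is $\nu_1$.
\end{proof}

Formula \eqref{flow} also gives the Poisson bracket. Modulo $\hbar^2$, the dual PBW generators act as $2\hbar\,\mathsf e_\beta$, and their differentials at $1\in\N$ are dual to the vector fields $\mathsf f_\beta$. Taking the part of \eqref{flow} linear in $m$, we get $J\equiv1+2\hbar\sum_{\beta,k}\gamma^k(\mathsf f_\beta)\otimes\mathsf e_\beta$. The bracket of $\O_s$ is induced by $2s+\sum\mathsf f_\beta\wedge\mathsf e_\beta$, and \eqref{rmat} follows.

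\begin{lemma}\label{hlem}
{\rm(i)} The functions $x\in\O(G)$ and $h^*x$ have the same lowest $\eta$-component. In particular, $h^*$ and $\Phi$ are injective.

{\rm(ii)} If $\gamma$ is aperiodic, then $h:G^\circ\to G$ is an open embedding that preserves the invariant volume form $\vol$.
\end{lemma}

\begin{proof}
(i) Regard $\eta$ as a cocharacter of $G\times G$, and put $h_t(g)=\eta(t)^{-1}\cdot h(\eta(t)\cdot g)$. Since $\nu$ is torus equivariant, $h_t$ is given by the same formula as $h$, with $\gamma$ replaced by $\mathsf x_a(z)\mapsto\mathsf x_{\gamma a}(t^{\eta(\alpha_a-\alpha_{\gamma a})}z)$. Thus $h_t$ is regular at $t=0$, and $h_0$ is the identity.

(ii) We show that $X=h(g)$ determines $H=(H_1,H_2)$, and hence $g$. Let $\N^a\subset\N$ be generated by the $\mathsf x_c(t)$ with $c\ne a$. These subgroups have trivial intersection, so it suffices to find all cosets $H\N^a$.

Let $a=(i,1)$, and let $\ell$ be the highest weight line in $V(\omega_{i^*})$. Then
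\[
H_1\nu_1w_0\ell=H_1g\ell=X(H_2^T)^{-1}\ell .
\]
The right side depends only on $X$ and $H\N^{a^\dagger}$. The left side determines $H\nu\N^a$, because $w_0\ell$ is the lowest weight line, of weight $-\omega_i$. By transposition the same holds for $a=(i,2)$. Now $H=\gamma(H\nu)$ and $\gamma(\N^a)\subseteq\N^{\gamma a}$. Therefore, for $a\in\Gamma_1$, the point $X$ and the coset $H\N^{a^\dagger}$ determine $H\N^{(a^+)^\dagger}$. By aperiodicity, $I$ splits into chains $a,a^+,a^{++},\dots$. At the start of a chain $a^\dagger\notin\Gamma_2$, so $H\in\N^{a^\dagger}$. Hence all cosets are determined.

An injective morphism of smooth complex varieties of equal dimension is an open embedding. So $h^*\vol/\vol$ is a unit of $\T^\cl$, that is, a monomial. The Jacobian of $h_t$ is this monomial times a power of $t$, and it tends to $1$ as $t\to0$. So the monomial equals $1$.
\end{proof}

\begin{lemma}\label{classical}
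If $\gamma$ is aperiodic, then $h^*\O(G)=\UU(\Sigma_\gamma^\cl)$.
\end{lemma}

\begin{proof}
Let $Y_k$ be the spectrum of the classical counterpart of $\T^{(k)}$. By the description of the graded components of $\T^{(k)}$, elements of $\T^{(k)}\cap\T_R$ specialize into $\O(Y_k)$. So Theorem~\ref{laurent} and Lemma~\ref{spec} show that $h$ extends to a morphism $Y_k\to G$ for each $k$.

Let $\Omega=\bigwedge_k d\log x_k$. Up to sign, this form is unchanged by mutations and by changes of basis in $M$. If $k$ is stable, then $Y_k$ is a product of a line and a torus, and $x_k\Omega$ is a regular nowhere vanishing form on it. If $k$ is mutable, then $Y_k$ is the smooth hypersurface given by the exchange relation. It is covered by two cluster tori up to codimension two, so $\Omega$ is regular and nowhere vanishing on it.

The analogous varieties for $\Sigma_0$ are open subsets of $G$, by the specialization of Theorem~\ref{standard}. It follows that the monomial $\vol/\Omega$ is proportional to $D=\prod_{a\in I}D_a$. Since $\varepsilon_j(D)=1$ for all $j$, we have $v_k(D)=0$ for the mutable indices of $\Sigma_\gamma$, and $v_k(D)=1$ for the stable ones. Hence $h^*\vol=\vol$ vanishes nowhere on any $Y_k$. The morphisms $Y_k\to G$ are thus \'etale and birational, so they are open embeddings.

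Suppose that a prime divisor of $G$ misses all their images. Since $\O(G)$ is factorial, the divisor has an equation $\varphi$. Then $h^*\varphi$ is a unit on every $Y_k$, hence a monomial with all $v_k=0$. So $\varphi$ is constant, a contradiction. Therefore each element of $\bigcap_k\O(Y_k)=\UU(\Sigma^\cl_\gamma)$ comes from a function that is regular on $G$ outside codimension two, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{onto}]
Only the surjectivity of $\Phi$ remains. Give $V(\lambda)^*\otimes V(\lambda)$ the degree $\sum_{\beta>0}\langle\lambda,\beta^\vee\rangle$. This defines algebra filtrations by finite-dimensional spaces $\O_s^{\le d}$ and $\O(G)^{\le d}$ of equal dimensions. On $\O(G)$ the degree is additive on products, because the associated graded ring is a domain \cite{Po}. With $D$ as above, put
\[
L_d=\bigcup_nD^{-n}\O_s^{\le d+n\deg D}\subset\T,
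\]
and define $L^\cl_d\subset\T^\cl$ in the same way. Then $L_d\cap\T_R$ specializes into $L_d^\cl$, and $L_d^\cl\cap\O(G)=\O(G)^{\le d}$. Since $W_a\in L_0$, we have $\Phi(\O_s^{\le d})\subseteq L_d$, and likewise for $h^*$.

If $h^*x\in L_d^\cl$, then $x\in\O(G)^{\le d}$. Indeed, $L_d^\cl$ is graded by weights, so by Lemma~\ref{hlem}(i) the lowest $\eta$-component of $x$ lies in $\O(G)^{\le d}$. We subtract it from $x$ and repeat.

Let $V$ be a finite-dimensional subspace of $\UU(\Sigma_\gamma)\cap L_d$. The specialization of $V\cap\T_R$ has the same dimension as $V$ and lies in $\UU(\Sigma^\cl_\gamma)\cap L_d^\cl$. By Lemma~\ref{classical} and the previous paragraph, this space is $h^*\O(G)^{\le d}$. Hence $\dim V\le\dim\O_s^{\le d}$. As $\Phi$ is injective, we conclude that $\Phi(\O_s^{\le d})=\UU(\Sigma_\gamma)\cap L_d$.

Finally, every $f\in\UU(\Sigma_\gamma)$ lies in some $L_d$, since \eqref{bound} for $\Sigma_0$ gives $D^nf\in\O_s$ for large $n$.
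\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Transport $\Sigma_\gamma$ by $\Phi^{-1}$. Part (ii) is Theorem~\ref{onto}. Part (i) follows from Theorem~\ref{seedthm}, since the forms $v_k$ and the exponents occurring in the $W_a$ do not depend on $s$.

Global toric actions correspond to linear forms on $M$ that vanish on all $b_k$. These form a space of dimension $2r-|\Gamma_1|$. The element $X^{b_k}$ has weight $0$ for $k\in S_0$, and weight $\alpha_a-\alpha_{\gamma a}$ for $k=a\in\Gamma_1$. The weights of monomials span $P\otimes\Q$, so the subtorus in (iii) accounts for the whole space.

In (iv) only compatibility is left. For rational $s$, the specialized variables are log-canonical with coefficient matrix $\Lambda$, which satisfies \eqref{compat} with constants independent of $s$. Both the bracket and $\Lambda$ are affine in $s$, so the same holds for complex $s$.

It remains to compare two double reduced words. The seeds $\Sigma_0$ and $\Sigma_\gamma$ have the same based torus and the same $v_k$ and $b_k$ for $k\in S_0$. This persists under mutations in $S_0$, as for the quasi-isomorphisms of \cite{Fr}. Indeed, the two new variables differ by a monomial in the $D_a$, and the $X^{b_l}$, $l\in S_0$, mutate by the same rule in both seeds. By Theorem~\ref{standard}, we can thus mutate $\Sigma_\gamma$ into the based torus of the second word. Since $\Phi$ does not depend on the word, Lemma~\ref{basic}(i) identifies the result with the seed attached to that word.
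\end{proof}

\section{Relation between $\A$ and $\UU$}\label{gapsec}

In this section $q=1$. It was shown in \cite{GSVCG} that $\A\ne\UU$ for the Cremmer--Gervais structure on $3\times3$ matrices; see also \cite{BMS}. The same gap was conjectured for every exotic cluster structure \cite{GSVCG,GSVmem}. We show that it is absent for the triples of minimal size, studied in \cite{Ei}, whose two roots are orthogonal.

\begin{theorem}\label{nogap}
Let $G=SL_n$ and $|i-j|\ge2$. In the cluster structure attached to the Poisson--Lie brackets of the triple $\alpha_i\mapsto\alpha_j$, every matrix entry is proportional to a cluster or stable variable. Consequently, $\A=\UU=\O(SL_n)$.
\end{theorem}

\begin{lemma}\label{two}
Let $f$ be an irreducible element of $\UU\cong\O(G)$, expanded in some seed. If $f$ has one term, it is proportional to a variable of the seed. If $f$ has two terms and $x_k$ occurs with a negative exponent, then $f$ is proportional to $x_k'$.
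\end{lemma}

\begin{proof}
Monomials in $\UU$ have nonnegative exponents. This proves the first claim, and shows that all cluster variables are irreducible. In the second case $k$ is mutable. A component of $f$ of negative degree in $x_k$ is divisible by the exchange binomial, so it contains both terms. Thus $x_k'$ divides $f$ in the Laurent ring. Since $\O(G)$ is factorial and $x_k'$ is not a monomial, it divides $f$ in $\UU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nogap}]
Here $\Gamma_1=\{a,b\}$, with $a=(j,1)$, $b=(i,2)$, $\gamma a=(i,1)$ and $\gamma b=(j,2)$. A cycle would force $i=j=n/2$, so $\gamma$ is aperiodic. The matrix $X=h(g)$ is obtained from $g$ by adding $W_a$ times row $i+1$ to row $i$, and $W_b$ times column $j+1$ to column $j$. Its minors are irreducible in $\UU=h^*\O(G)$. By Theorem~\ref{mainthm}, we may use any double reduced word.

If $l\ne i$ and $m\ne j$, then $X_{lm}=g_{lm}$. This is a monomial for a suitable word, so Lemma~\ref{two} applies.

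Write $[p_1,\dots,p_t]$ for the permutation that begins with $p_1,\dots,p_t$ and then increases. For $m\ne j$, take a word passing through
\[
([i,i+1],[m]),\qquad([i+1,i],[m]),\qquad(s_jw_0,e).
\]
It exists because $j$ precedes $j+1$ in $[i+1,i]$. Its minors include $g_{im}$, $g_{i+1,m}$ and $\Delta_a$, so $X_{im}=g_{im}+W_ag_{i+1,m}$ has two terms. The second term is homogeneous and is not regular on $G$, so by Lemma~\ref{hlem}(i) it does not lie in $\UU$. Hence it has a negative exponent, and $X_{im}$ is proportional to a cluster variable. The entries $X_{lj}$ with $l\ne i$ are treated by transposition.

For $X_{ij}$, take a word passing through
\begin{gather*}
(e,s_iw_0),\qquad([i,i+1],[j+1,j]),\qquad([i+1,i],[j+1,j]),\\
([i+1,i],[j,j+1]),\qquad(s_jw_0,e).
\end{gather*}
Its minors include $\Delta_a$, $\Delta_b$, $g_{i,j+1}$, $g_{i+1,j}$, $g_{i+1,j+1}$ and the minor $\delta$ in rows $i,i+1$ and columns $j,j+1$. Both $\delta$ and $g_{i+1,j+1}$ are fixed by $h^*$, so they are variables of $\Sigma^\cl_\gamma$. They differ from $x_a$ and $x_b$, since $v_a$ and $v_b$ vanish on them.

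On both terms of $X_{i,j+1}$ we have $v_b=0$, and $v_k\ge0$ for all $k\ne a$. By the argument above, $X_{i,j+1}$ is proportional to $x_a'$, and the exchange relation at $a$ does not involve $x_b$. Symmetrically, $X_{i+1,j}$ is proportional to $x_b'$, and the exchange relation at $b$ does not involve $x_a$. After mutating at $a$ and $b$, the expansion
\[
X_{ij}=\frac{\delta+X_{i,j+1}X_{i+1,j}}{g_{i+1,j+1}}
\]
has two terms and a negative exponent. Lemma~\ref{two} completes the proof.
\end{proof}

\section{Further directions}

1. Periodic triples are not covered by Theorem~\ref{mainthm}. They include all nontrivial Poisson--Lie classes when $w_0=-1$, see \cite{ES}. The embedding $\Phi$ still exists for them, but the forms $v_k$ become linearly dependent. It would be interesting to describe its image by quantum generalized exchange relations.

2. We have worked over $\K$ and $R$. One may ask whether $\Phi$ identifies integral forms over $\mathbb Z[q^{\pm1/N}]$, and whether the canonical bases of cluster theory provide analogues of the dual canonical basis for Belavin--Drinfeld quantum groups.

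3. In view of Theorem~\ref{nogap}, it remains to determine for which triples the cluster algebra equals the upper cluster algebra.

\begin{thebibliography}{99}

\bibitem{BD} A.~Belavin and V.~Drinfeld, \textit{Solutions of the classical Yang--Baxter equation for simple Lie algebras}. Funktsional. Anal. i Prilozhen. \textbf{16} (1982), 1--29.

\bibitem{BFZ} A.~Berenstein, S.~Fomin, and A.~Zelevinsky, \textit{Cluster algebras. III. Upper bounds and double Bruhat cells}. Duke Math. J. \textbf{126} (2005), 1--52.

\bibitem{BK} A.~Berenstein and D.~Kazhdan, \textit{Geometric and unipotent crystals. II}. Contemp. Math. \textbf{433} (2007), 13--88.

\bibitem{BS} A.~Berenstein and K.~Schmidt, \textit{Factorizable module algebras}. arXiv:1701.05798.

\bibitem{BZ} A.~Berenstein and A.~Zelevinsky, \textit{Quantum cluster algebras}. Adv. Math. \textbf{195} (2005), 405--455.

\bibitem{BMS} E.~Bucher, J.~Machacek, and M.~Shapiro, \textit{Upper cluster algebras and choice of ground ring}. arXiv:1802.04835.

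\bibitem{DP} C.~De Concini and C.~Procesi, \textit{Quantum groups}. Lecture Notes in Math. \textbf{1565}, Springer, 1993, 31--140.

\bibitem{Ei} I.~Eisner, \textit{Exotic cluster structures on $SL_n$ with Belavin--Drinfeld data of minimal size, I, II}. arXiv:1412.5352, arXiv:1511.08234.

\bibitem{ES} I.~Eisner and S.~Stella, \textit{Exotic cluster structures on $Sp_{2n}$}. arXiv:2611.22053.

\bibitem{ESS} P.~Etingof, T.~Schedler, and O.~Schiffmann, \textit{Explicit quantization of dynamical r-matrices for finite dimensional semisimple Lie algebras}. J. Amer. Math. Soc. \textbf{13} (2000), 595--609.

\bibitem{FZ} S.~Fomin and A.~Zelevinsky, \textit{Double Bruhat cells and total positivity}. J. Amer. Math. Soc. \textbf{12} (1999), 335--380.

\bibitem{Fr} C.~Fraser, \textit{Quasi-homomorphisms of cluster algebras}. Adv. in Appl. Math. \textbf{81} (2016), 40--77.

\bibitem{GLSq} C.~Geiss, B.~Leclerc, and J.~Schr\"oer, \textit{Cluster structures on quantum coordinate rings}. Selecta Math. \textbf{19} (2013), 337--397.

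\bibitem{GLS} C.~Geiss, B.~Leclerc, and J.~Schr\"oer, \textit{Quantum cluster algebras and their specializations}. J. Algebra \textbf{558} (2020), 411--422.

\bibitem{GSVM} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{Cluster structures on simple complex Lie groups and Belavin--Drinfeld classification}. Mosc. Math. J. \textbf{12} (2012), 293--312.

\bibitem{GSVCG} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{Cremmer--Gervais cluster structure on $SL_n$}. arXiv:1308.2558.

\bibitem{GSVmem} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{Exotic cluster structures on $SL_n$: the Cremmer--Gervais case}. arXiv:1307.1020.

\bibitem{GSVple} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{A plethora of cluster structures on $GL_n$}. Mem. Amer. Math. Soc. \textbf{297} (2024).

\bibitem{GSVuni} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{A unified approach to exotic cluster structures on simple Lie groups}. arXiv:2308.16701.

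\bibitem{GS} A.~Goncharov and L.~Shen, \textit{Quantum geometry of moduli spaces of local systems and representation theory}. arXiv:1904.10491.

\bibitem{GY} K.~Goodearl and M.~Yakimov, \textit{The Berenstein--Zelevinsky quantum cluster algebra conjecture}. J. Eur. Math. Soc. \textbf{22} (2020), 2453--2509.

\bibitem{IO} A.~Isaev and O.~Ogievetsky, \textit{On quantization of r-matrices for Belavin--Drinfeld triples}. arXiv:math/0010190.

\bibitem{Jo} A.~Joseph, \textit{Quantum groups and their primitive ideals}. Springer, 1995.

\bibitem{Lu} G.~Lusztig, \textit{Introduction to quantum groups}. Birkh\"auser, 1993.

\bibitem{Po} V.~Popov, \textit{Contraction of the actions of reductive algebraic groups}. Math. USSR-Sb. \textbf{58} (1987), 311--335.

\bibitem{QY} F.~Qin and M.~Yakimov, \textit{Partially compactified quantum cluster structures on simple algebraic groups and the full Berenstein--Zelevinsky conjecture}. To appear in J. Eur. Math. Soc., arXiv:2504.05134.

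\end{thebibliography}
\end{document}
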